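\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ques}{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{notation}{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\olC}{\widehat{\mathbb{C}}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\modu}{mod}

\title[Area of Fatou boundaries]{Boundaries of bounded Fatou components\\ and of Newton basins have zero area}
\author{Claude}
\date{Autonomous unpublished manuscript}

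\begin{document}

\begin{abstract}
The boundary of a bounded attracting or parabolic Fatou component of a polynomial has zero area. So does the boundary of any attracting or parabolic component of a Newton map, in particular of a component of a root basin. No assumption is made on the degree, on critical recurrence or on renormalizability.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Lebesgue measure of the boundary of a single Fatou component. We work with two families of rational maps: the polynomials, and the Newton maps
$$f_p(z)=z-\frac{p(z)}{p'(z)}$$
of polynomials $p$. The topology of these boundaries is understood. Roesch and Yin \cite{RY} proved that a bounded Fatou component of a polynomial is a Jordan domain, unless perhaps it is eventually mapped to a Siegel disk. Wang, Yin and Zeng \cite{WYZ} proved that the components of the root basins of a Newton map have locally connected boundaries.

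A Jordan curve may have positive area. So may a polynomial Julia set, by the work of Buff--Ch\'eritat \cite{BC} and Avila--Lyubich \cite{AL}. This leaves the following question.

\begin{ques}
Can a bounded Fatou component of a polynomial, or an immediate root basin of a Newton map, have a boundary of positive area?
\end{ques}

We answer it in all cases other than Siegel disks.

\begin{thm}\label{th:poly}
Let $U$ be a bounded Fatou component of a polynomial of degree at least two. If $U$ is not eventually mapped to a Siegel disk, then $\partial U$ has zero area.
\end{thm}

\begin{thm}\label{th:newton}
Let $U$ be a Fatou component of the Newton map of a polynomial with at least two distinct roots. If $U$ is not eventually mapped to a Siegel disk, then $\partial U$ has zero area. In particular, every component of every root basin has a boundary of zero area.
\end{thm}

Two comments are in order. (i) The word ``bounded'' cannot be removed from Theorem \ref{th:poly}, since the boundary of the basin of infinity is the Julia set. Moreover, cubic Newton maps and cubic polynomials with a superattracting fixed point can contain quasiconformal copies of quadratic Julia sets of positive area \cite{DH,Mc}. So neither theorem follows from the vanishing of the area of the Julia set. (ii) Our method says nothing about Siegel disks, and gives no bound on Hausdorff dimension.

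The earlier results that we know of deduce a null boundary from expansion along it, or from a null Julia set. They cover non-recurrent maps \cite{Ur}, maps satisfying Collet--Eckmann or summability conditions \cite{GS}, and the case of one non-renormalizable critical point of local degree two, to which the argument of Lyubich and Shishikura \cite{Ly,Sh1} applies. That argument rests on the divergence of a series of moduli. This divergence is not available for several recurrent critical points or for one of higher order. Even the Fibonacci polynomial of degree four has been treated only recently \cite{Zh}. For the measure of maximal entropy in place of area, see \cite{HT}.

Both theorems come from one criterion. The puzzles that it refers to are defined in Section \ref{sec:puzzles}. A point is called \emph{wandering} if its orbit is infinite.

\begin{thm}\label{th:criterion}
Let $f$ be a rational map with a puzzle adapted to a compact forward invariant set $X\subset\J_f$. Let $E\subset X$ be measurable with $f(E)\subset E$. Assume that every wandering point of $X$ has a neighborhood $N$ such that $f$ is injective on $E\cap N$. Then $E$ has zero area.
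\end{thm}

Lim \cite{Lim} proved that a rational map is conservative on any forward invariant subset of its Julia set on which it is injective, and asked whether such a set is always null. His theorem does not apply to $\partial U$, on which the map is only locally injective. Our criterion answers his question for one class of maps.

\begin{cor}\label{cor:lim}
Let $f$ be a Newton map that is non-renormalizable in the sense of \cite{RYZ}. Every measurable forward invariant subset of $\J_f$ on which $f$ is injective has zero area.
\end{cor}

The proof follows the plan by which Roesch, Yin and Zeng \cite{RYZ} exclude invariant line fields for non-renormalizable Newton maps. Small neighborhoods of a point $x$ are mapped with bounded degree either onto a fixed disk (the \emph{elevator condition}) or onto the pieces of an enhanced nest around a persistently recurrent critical point $c$. In the first case the Fatou set provides holes in $E$. In the second case \cite{RYZ} uses the branching at $c$ to rule out a line field, through a criterion of Shen \cite{Shen}. We use it to rule out area. The local rotation about $c$ that preserves the fibers of $f$ moves $E$ off itself, so $E$ fills at most about half of any small disk centered at $c$. The complex bounds carry this deficit back to $x$.

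The first entry arguments of Section \ref{sec:elevator} are adapted from \cite[Section 5]{RYZ}. The use of complex bounds to transport Lebesgue density to a critical point appears in the work of Clark, Drach, Kozlovski and van Strien \cite{CDKS}, who use it to bound the number of ergodic components of a non-renormalizable box mapping. The present paper adds two things. One is the half-density obstruction. The other is that the whole analysis is localized to $X$, so that the rest of the Julia set may contain Cremer points, Siegel boundaries or infinitely renormalizable pieces.

Section \ref{sec:distortion} contains two distortion lemmas, and Section \ref{sec:facts} collects facts on basins. In Section \ref{sec:puzzles} we define adapted puzzles and construct them for both families. Sections \ref{sec:elevator} and \ref{sec:minimal} treat points with a non-minimal and a minimal limit set, respectively. The theorems are proved in Section \ref{sec:proofs}.

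\begin{notation}
The following conventions hold throughout.
\begin{itemize}
\item $\D$ is the unit disk, $D(a,r)$ is a Euclidean disk, and $\mes$ is planar Lebesgue measure. A \emph{topological disk} is a domain conformally equivalent to $\D$. We write $A\Subset B$ if $\ol A$ lies in the interior of $B$.
\item $\J_f$ is the Julia set of $f$, and $\omega_f(x)$ is the limit set of the orbit of $x$. A non-empty compact invariant set is \emph{minimal} if it has no proper non-empty compact forward invariant subset.
\item If $f^n(x)$ lies in a domain $W$, the \emph{pullback} of $W$ to $x$ by $f^n$ is the component of $f^{-n}(W)$ containing $x$. Its \emph{degree} is the degree of $f^n$ on it.
\end{itemize}
\end{notation}

\section{Two distortion lemmas}\label{sec:distortion}

The first lemma pulls back a set of definite area by a map of bounded degree.

\begin{lem}\label{lem:pull}
Let $F:W'\to W$ be a proper holomorphic map of degree at most $\delta$ between topological disks in $\C$, and let $\psi:\D\to W$ be conformal. Let $0<\rho<1$ and $a>0$. Assume that $x\in W'$ satisfies $|\psi^{-1}(F(x))|\le\rho$, and that $H\subset D(0,\rho)$ is measurable with $\mes(H)\ge a$. Then there are $C=C(\delta,\rho,a)$ and $0<r\le C\dist(x,\partial W')$ such that
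$$\mes\big(D(x,r)\cap F^{-1}(\psi(H))\big)\ge r^2/C.$$
\end{lem}

\begin{proof}
Let $\phi:\D\to W'$ be conformal with $\phi(0)=x$, and put $b=\psi^{-1}\circ F\circ\phi$. For $w\in H$, the map $(b-w)/(1-\bar wb)$ is a Blaschke product of degree at most $\delta$. The product of the moduli of its zeros is the modulus of its value at $0$, which is at most $\rho_1=2\rho/(1+\rho^2)<1$. Hence one of the zeros has modulus at most $s=\rho_1^{1/\delta}$.

It follows that $H'=b^{-1}(H)\cap\ol{D(0,s)}$ is mapped onto $H$. Since $|b'|\le(1-s^2)^{-1}$ on $H'$, we get $\mes(H')\ge a(1-s^2)^2$. Put $r=|\phi'(0)|/(1-s)^2$. By Koebe's theorems, $\phi(H')\subset D(x,r)$, we have $|\phi'|\ge(1-s)|\phi'(0)|/8$ on $H'$, and $|\phi'(0)|\le4\dist(x,\partial W')$. The lemma follows.
\end{proof}

The second lemma finds such a set near a critical point.

\begin{lem}\label{lem:half}
Let $F$ be a non-constant holomorphic function near $c\in\C$ with $F'(c)=0$. Let $E$ be a measurable set such that $F$ is injective on $E\cap N$ for some neighborhood $N$ of $c$. If $W\ni c$ is a sufficiently small topological disk and $\psi:\D\to W$ is conformal with $\psi(0)=c$, then
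$$\mes\big(D(0,1/2)\sm\psi^{-1}(E)\big)\ge a_0,$$
where $a_0>0$ is an absolute constant.
\end{lem}

\begin{proof}
There is a local coordinate $\zeta$, with $\zeta(c)=0$ and $\zeta'(c)=1$, in which $F=F(c)+A\zeta^\ell$ with $\ell\ge2$. The rotation $\tau:\zeta\mapsto e^{2\pi i/\ell}\zeta$ satisfies $F\circ\tau=F$. So near $c$ the sets $E$ and $\tau(E)$ have at most the point $c$ in common. In the coordinate $\zeta$, the set $E$ therefore fills at most half of each small disk centered at $0$. Consequently, for small $r$,
$$\mes\big(D(c,r/2)\sm E\big)\ge\tfrac13\mes\big(D(c,r/2)\big)=\pi r^2/12 .$$
Take $r=\dist(c,\partial W)$. By the Schwarz lemma, $\psi^{-1}$ maps $D(c,r/2)$ into $D(0,1/2)$. By Koebe's theorems, its derivative there has modulus at least $1/(27r)$. So we may take $a_0=\pi/(12\cdot27^2)$.
\end{proof}

\section{Some facts on basins}\label{sec:facts}

We start with a standard consequence of linearization and of the Leau--Fatou flower theorem; see \cite[\S\S8, 10]{Mi}.

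\begin{lem}\label{lem:local}
Let $\beta$ be a fixed point of a rational map $F$ which is repelling or has multiplier $1$. Let $h$ be the local inverse of $F$ fixing $\beta$. Every sufficiently small closed disk $O$ centered at $\beta$ has the following properties.
\begin{enumerate}
\item The only point of $\J_F$ whose orbit stays in $O$ is $\beta$.
\item If $w\in F(O)\sm\{\beta\}$ and $h^j(w)\in O$ for all $j\ge1$, then all the maps $h^j$ are defined and univalent on one neighborhood of $w$.
\end{enumerate}
\end{lem}

In particular, an orbit in the Julia set which converges to a repelling or parabolic cycle must land on it.

\subsection{Polynomials}\label{sub:poly}
Let $f$ be a polynomial with connected Julia set, and let $U$ be a bounded attracting or parabolic component with $f(U)=U$. By \cite[Theorem 1]{RY}, $\partial U$ is a Jordan curve. A Riemann map therefore conjugates $f|_{\ol U}$ to the restriction to $\ol\D$ of a finite Blaschke product $b$ of degree at least two.

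\begin{lem}\label{lem:circle}
The map $f:\partial U\to\partial U$ is locally injective, and the backward orbit of each point under it is dense in $\partial U$. Every periodic point on $\partial U$ is repelling or parabolic.
\end{lem}

\begin{proof}
The first assertion holds because $b$ has no critical point on $\partial\D$. For the second, it suffices to show that $\J_b=\partial\D$. Otherwise the Fatou set of $b$ is connected, and $b^n$ converges to the Denjoy--Wolff point on an arc of $\partial\D$. Then $f^n$ converges on an arc of $\partial U$ to the attracting or parabolic fixed point of $U$. This is impossible, since only countably many points of $\J_f$ can converge to that fixed point.

A periodic point of $b$ on $\partial\D$ is either the Denjoy--Wolff point, which corresponds to the parabolic point of $U$, or is repelling for $b$. In the latter case, linearization gives an arc in $\D$ which ends at that point and is mapped over itself by an iterate of $b$. Transfer this arc to $U$ and apply the snail lemma \cite[Lemma 16.2]{Mi} to the local inverse of the corresponding iterate of $f$.
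\end{proof}

\subsection{Newton maps}\label{sub:newton}
The degree $d$ of a Newton map $f$ is the number of distinct roots. Its fixed points are the roots, which are attracting, and $\infty$, which is repelling. Its Julia set is connected \cite{Sh2}, and is a quasicircle when $d=2$. Let $B_f$ be the union of the root basins, and put $\Omega=\bigcup_{n\ge0}f^{-n}(\infty)$.

Assume $d\ge3$. After a quasiconformal surgery in $B_f$, the map becomes a Newton map which is postcritically finite on $B_f$; see \cite[Section 3]{RYZ}. The two maps are conjugate near their Julia sets by a quasiconformal homeomorphism of $\olC$, which preserves null sets. \emph{So we always assume that $f$ is postcritically finite on $B_f$.}

Each component $B$ of $B_f$ then has a B\"ottcher coordinate $\Phi_B:B\to\D$ and internal rays. All the fixed internal rays land at $\infty$. Their union with $\infty$ is the \emph{channel graph} $\Delta$, which contains every fixed point of $f$.

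Let $B$ be an immediate root basin, with root $\xi$, and put $\nu=\deg(f|_B)\ge2$. By \cite[Theorem 1.1]{WYZ}, $\partial B$ is locally connected. So the ray $R(t)=\Phi_B^{-1}([0,1)e^{2\pi it})$ lands at a point $\gamma(t)$, the map $\gamma:\mathbb R/\Z\to\partial B$ is continuous and onto, and $f(\gamma(t))=\gamma(\nu t)$.

\section{Puzzles adapted to an invariant set}\label{sec:puzzles}

\subsection{Definition and first entries}
Let $f$ be a rational map of degree $d\ge2$. Let $\Gamma\subsetneq\olC$ be a compact set with non-empty interior such that $f(\Gamma)\subset\Gamma$. By Montel's theorem the interior of $\Gamma$ lies in the Fatou set, so $\J_f$ is nowhere dense. We normalize so that $\infty\in\Gamma$, and put
$$\Gamma_n=f^{-n}(\Gamma),\qquad\Gamma_\infty=\bigcup_{n\ge0}\Gamma_n .$$
A component of $\olC\sm\Gamma_n$ is a \emph{piece} of depth $n$, and $P_n(x)$ denotes the one containing $x$. Two pieces are disjoint or nested. The map $f$ sends each piece of depth $n+1$ properly onto a piece of depth $n$.

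\begin{defi}\label{def:adapted}
Let $X\subset\J_f$ be compact with $f(X)\subset X$. We call $\Gamma$ a \emph{puzzle adapted to $X$} if the following hold.
\begin{itemize}
\item[(P1)] All pieces are topological disks, and only finitely many of each depth meet $X$.
\item[(P2)] The set $\Gamma\cap X$ is finite, and every periodic point in $X$ is repelling or parabolic.
\item[(P3)] The supremum of the spherical diameters of the sets $\ol P\cap X$, over the pieces $P$ of depth $n$, tends to $0$ as $n\to\infty$.
\item[(P4)] For each $x\in X\sm\Gamma_\infty$ there is $n$ with $P_n(x)\Subset P_0(x)$.
\end{itemize}
\end{defi}

These conditions pass to the iterates of $f$. By (P2), wandering points of $X$ avoid $\Gamma_\infty$. If $W$ is a topological disk disjoint from $\Gamma$, then all its pullbacks are topological disks. This follows from the maximum principle applied to the proper maps between the pieces containing them.

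Suppose that the orbit of $x$ meets a piece $P$. The \emph{first entry time} is the least $r\ge0$ with $f^r(x)\in P$. Let $L_x(P)$ be the pullback of $P$ to $x$ by $f^r$. Let $\delta_0$ be the product of the local degrees of $f$ at its critical points.

\begin{lem}\label{lem:entry}
The degree of $f^r:L_x(P)\to P$ is at most $\delta_0$.
\end{lem}

\begin{proof}
Put $L=L_x(P)$. If $f^i(L)$ meets $f^j(L)$ with $0\le i<j<r$, then $f^i(L)\subset f^j(L)$. Hence $f^{i+r-j}(x)\in P$, contrary to the choice of $r$. So each critical point lies in at most one of the disks $f^i(L)$, $0\le i<r$. The Riemann--Hurwitz formula gives the bound.
\end{proof}

\subsection{Polynomials}

\begin{prop}\label{prop:polypuzzle}
Let $f$ and $U$ be as in \S\ref{sub:poly}. Then some iterate of $f$ has a puzzle adapted to $\partial U$.
\end{prop}

\begin{proof}
Put $X=\partial U$, and let $U_\infty\ni\infty$ be the basin of infinity. After passing to an iterate, $b$ has a repelling fixed point on $\partial\D$. Let $z_0\in X$ correspond to it. Linearization of $b$ gives an arc $\alpha\subset U\cup\{z_0\}$ ending at $z_0$ such that $f(\alpha)=\alpha\cup\alpha'$, where $\alpha'$ is a compact arc in $U$. Since $z_0$ is repelling or parabolic, the set of external rays landing at $z_0$ is finite and non-empty \cite[\S18]{Mi}.

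Let $D_U$ be a forward invariant closed disk whose interior is entered by every orbit in $U$. In the attracting case we take $D_U\subset U$. In the parabolic case we take the closure of an attracting petal, contained in $U$ except for the parabolic point. Let $\Gamma$ be the union of $D_U$, the sets $f^n(\alpha)$ for $n\ge0$, the external rays landing at $z_0$, and the closed exterior of an equipotential.

Since $f^n(\alpha')\subset D_U$ for large $n$, the set $\Gamma$ is compact, connected and forward invariant. It lies in $U\cup U_\infty\cup X$, and it meets $\J_f$ in at most two points. Every compact subset of $U\cup U_\infty$ lies in the interior of some $\Gamma_n$.

The pieces of depth $0$ are topological disks in $\C$, hence so are their pullbacks by the polynomial $f$. Each set $\Gamma_n\cap X$ is finite, so it cuts $X$ into finitely many arcs. This gives (P1), and (P2) follows from Lemma \ref{lem:circle}.

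Let $x\ne y$ be points of $X$. By Lemma \ref{lem:circle}, there are iterated preimages $a,a'\in X$ of $z_0$ that separate $x$ from $y$ in $X$. For large $n$, the set $\Gamma_n$ contains external rays landing at $a$ and $a'$, and lifts of a terminal part of $\alpha$ landing at $a$ and $a'$ from inside $U$. Increasing $n$, we can join these two lifts by an arc in $U\cap\Gamma_n$. So $\Gamma_n$ contains a Jordan curve that separates $x$ from $y$. Thus $x$ and $y$ have neighborhoods which are not both met by the closure of any piece of depth at least $n$. Compactness of $X\times X$ gives (P3).

Finally let $x\in X\sm\Gamma_\infty$. The set $\bigcap_n\ol{P_n(x)}$ avoids $U\cup U_\infty$, and by (P3) it meets $X$ only at $x$. So it avoids $\Gamma$, which gives (P4).
\end{proof}

\subsection{Newton maps}\label{sub:newtonpuzzle}
Let $f$ be as in \S\ref{sub:newton}. We use the puzzle of \cite{WYZ}, in the form given in \cite[Propositions 4.1, 4.2, Lemma 4.3 and the remark after it]{RYZ}. These statements hold whether or not $f$ is renormalizable.

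\begin{thm}[\cite{WYZ,RYZ}]\label{th:WYZ}
There is a finite graph $G$ with $f(G)\subset G$ and $f^j(G)=\Delta$ for some $j$, with the following properties. Let $\Gamma$ be the union of $G$ and the disks $\{|\Phi_{B'}|\le1/2\}$, where $B'$ runs over the finitely many components of $B_f$ meeting $G$. Then:
\begin{enumerate}
\item there are finitely many pieces of each depth, and all are Jordan domains;
\item if a piece $P$ of positive depth satisfies $P\subset f(P)$, then $\infty\in\partial P$;
\item for $z\in\Omega$, the union of the pieces of depth $n$ whose closures contain $z$ shrinks to $z$ as $n\to\infty$.
\end{enumerate}
\end{thm}

Here $\Gamma\cap\J_f$ is finite, $\Gamma_\infty=B_f\cup\Omega$, and each point of $B_f$ is interior to some $\Gamma_n$. Together with (3), this gives the following fact.
\begin{equation}\label{eq:nested}
\text{If }z\notin\Gamma_\infty,\text{ then }P_n(z)\Subset P_0(z)\text{ for all large }n.
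\end{equation}
Indeed, $\bigcap_n\ol{P_n(z)}$ avoids both $B_f$ and $\Omega$.

Fix an immediate root basin $B$. The set $\Gamma_n\cap B$ is contained in the union of a disk $\{|\Phi_B|\le r_n\}\subset\Gamma_n$ and rays landing in $\Omega$. Therefore
\begin{equation}\label{eq:ray}
R(t)\subset\Gamma_n\cup P_n(\gamma(t))\qquad\text{whenever }\gamma(t)\notin\Omega.
\end{equation}
Statements close to the next lemma are proved in \cite{WYZ}. We give a direct proof of the form that we need, which also rests on counting fixed points.

\begin{lem}\label{lem:separate}
If $s\ne t$ and $\gamma(s),\gamma(t)\notin\Omega$, then $P_n(\gamma(s))\ne P_n(\gamma(t))$ for some $n$.
\end{lem}

\begin{proof}
Call a pair $\{s,t\}$ \emph{bad} if it satisfies the hypothesis but not the conclusion. We claim that the two angles of a bad pair are at distance $\lambda<1/(\nu+1)$ in $\mathbb R/\Z$. Granting this, $\{\nu s,\nu t\}$ is again a bad pair, at distance $\min(\nu\lambda,1-\nu\lambda)$. Since $1-\nu\lambda>1/(\nu+1)$, the claim forces this distance to be $\nu\lambda$. Repeating the argument gives a contradiction.

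To prove the claim, choose $n\ge1$ so that $P=P_n(\gamma(s))=P_n(\gamma(t))$ does not have $\infty$ in its closure. By Theorem \ref{th:WYZ}(2), the pieces $f(P)$ and $P_{n-1}(\gamma(s))$ are distinct, hence disjoint. Put $A=R(s)\cup R(t)\cup P$. Applying \eqref{eq:ray} at depth $n-1$, we see that $\{\nu s,\nu t\}\cap\{s,t\}=\emptyset$ and $A\cap f(A)=\{\xi\}$. Also $A\cap\Delta=\{\xi\}$.

Let $C\subset A$ be a Jordan curve made of initial segments of $R(s)$ and $R(t)$ and an arc in $P$. The set $\Delta\sm\{\xi\}$ is connected and avoids $C$. So one component $Y$ of $\olC\sm C$ avoids $\Delta$, and in particular contains no fixed point of $f$. Near $\xi$, the domain $Y$ is a sector bounded by $R(s)$ and $R(t)$. After relabeling and lifting to $\mathbb R$, its angles form an interval $I=(s,t)$, and $[s,t]$ contains no fixed angle. Hence multiplication by $\nu$ has a lift $\sigma$ with $u<\sigma(u)<u+1$ on $[s,t]$. In particular $\sigma([s,t])\subset(s,t+1)$.

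The set $f(C\sm\{\xi\})$ is connected and avoids $C$. If it lies outside $Y$, then $t<\sigma(s)<\sigma(t)<s+1$. This gives $\nu|I|<1-|I|$, which is the claim.

Suppose instead that it lies in $Y$. Then $\sigma(s)$ and $\sigma(t)$ belong to $I\cup(I+1)$. Their difference is $\nu|I|>|I|$, so $\sigma(s)\in I$ and $\sigma(t)\in I+1$. Use a M\"obius coordinate $w$ in which $\xi=\infty$. For small $\varepsilon$, the set $Y_\varepsilon=Y\sm\{|\Phi_B|\le\varepsilon\}$ is a bounded Jordan domain. Its boundary consists of a subarc $C'$ of $C$ and the arc of $\{|\Phi_B|=\varepsilon\}$ with angles in $[s,t]$. The latter arc is mapped into the curve $\Sigma=\{|\Phi_B|=\varepsilon^\nu\}$, which encloses $\ol{Y_\varepsilon}$.

The path $f|_{C'}$ lies in $Y$ and has its endpoints on the arc $\Sigma\cap Y$. Deform it inside $Y$, with its endpoints fixed, into that arc. This creates no fixed point on $C'$, because $Y\cap C'=\emptyset$. We obtain a map $\partial Y_\varepsilon\to\Sigma$ whose angle runs from $\sigma(s)$ to $\sigma(t)$, and then inside $I+1$ to $\sigma(s)+1$. This map has degree one for the counterclockwise orientations. Since $\Sigma$ encloses $\ol{Y_\varepsilon}$, the function $f(w)-w$ has winding number $1$ along $\partial Y_\varepsilon$. By the argument principle it has a zero in $Y_\varepsilon$. This contradicts the absence of fixed points in $Y$.
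\end{proof}

\begin{prop}\label{prop:newtonpuzzle}
The puzzle $\Gamma$ is adapted to $\partial B$. Every point of $E=\partial B\sm\Omega$ has a neighborhood $N$ such that $f$ is injective on $E\cap N$.
\end{prop}

\begin{proof}
Conditions (P1) and (P4) follow from Theorem \ref{th:WYZ}(1) and \eqref{eq:nested}. By Lemma \ref{lem:separate}, each point of $E$ is the landing point of exactly one ray $R(t)$. So a periodic point of $E$ is the landing point of a periodic ray, and is repelling or parabolic by the snail lemma. The only periodic point of $\Omega$ is $\infty$. This gives (P2).

Suppose that (P3) fails. Since each depth has finitely many pieces, there are points $x\ne y$ of $\partial B$ which lie in the closure of a common piece of every depth. By Theorem \ref{th:WYZ}(3), neither of them is in $\Omega$. So they lie in a common piece of every depth, contrary to Lemma \ref{lem:separate}.

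For the last assertion, suppose that $\gamma(s_k)\ne\gamma(t_k)$ are points of $E$ with the same image, both converging to $\gamma(t)\in E$. Uniqueness of angles gives $s_k\to t$, $t_k\to t$ and $\nu s_k=\nu t_k$. This is impossible for large $k$.
\end{proof}

\section{On points with a non-minimal limit set}\label{sec:elevator}

In this section and the next, $\Gamma$ is a puzzle adapted to $X$. The following definition is a variant of the one in \cite{RYZ}.

\begin{defi}
A wandering point $x\in X$ satisfies the \emph{elevator condition} if there are a topological disk $W$ disjoint from $\Gamma$ and integers $n_k\to\infty$ such that the points $f^{n_k}(x)$ lie in a compact subset of $W$, and the pullbacks of $W$ to $x$ by $f^{n_k}$ have bounded degree.
\end{defi}

\begin{lem}\label{lem:bounded}
Let $x\in X$ be wandering, and assume that $\omega_f(x)$ is not minimal. Then there are a piece $P$ and integers $n_k\to\infty$ such that $f^{n_k}(x)\in P$, and the pullbacks of $P$ to $x$ by $f^{n_k}$ have degree at most $\delta_0^2$.
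\end{lem}

\begin{proof}
Let $M\subsetneq\omega_f(x)$ be non-empty, compact and forward invariant. Choose $y\in\omega_f(x)\sm M$ and $z\in M$. By (P1), each point of $\omega_f(x)$ lies, at every depth, in the closure of a piece that the orbit of $x$ visits infinitely often. Let $P$ be such a piece for $y$. By (P3) we can take it so deep that $\ol P\cap M=\emptyset$. Let $Q_k$ be such a piece of depth $k$ for $z$.

Let $t_k$ be the first entry time of $x$ into $Q_k$. Let $s_k$ be the first entry time of $x_k=f^{t_k}(x)$ into $P$, and put $L_k=L_{x_k}(P)$. Since $f^{s_k}(z)\in M$, we have $z\notin\ol{L_k}$, and therefore $Q_k\not\subset L_k$. Both pieces contain $x_k$, so $L_k\subset Q_k$ and $L_k$ has depth greater than $k$. In particular $s_k\to\infty$. The pullback of $L_k$ to $x$ by $f^{t_k}$ lies in $L_x(Q_k)$. Two applications of Lemma \ref{lem:entry} give the result with $n_k=t_k+s_k$.
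\end{proof}

\begin{prop}\label{prop:nonminimal}
A wandering point $x\in X$ for which $\omega_f(x)$ is not minimal satisfies the elevator condition.
\end{prop}

\begin{proof}
Take $P$ and $n_k$ from Lemma \ref{lem:bounded}. We may assume that $y_k=f^{n_k}(x)$ converges to a point $y\in X$. If $y\in P$, take $W=P$.

Otherwise $y\in\partial P\subset\Gamma_\infty$. By (P2), some iterate $\beta=f^l(y)$ is a repelling or parabolic periodic point. Choose $q$ so that Lemma \ref{lem:local} applies to $F=f^q$ at $\beta$. Take the disk $O$ so small that $F(O)\sm\{\beta\}$ avoids the finite set $\Gamma\cap X$.

The points $z_k=f^l(y_k)$ belong to $\J_f\sm\{\beta\}$ and tend to $\beta$. So there is a first time $s_k$ at which $w_k=F^{s_k}(z_k)\notin O$, and $s_k\to\infty$. Passing to a subsequence, $w_k$ converges to a point $w\in X\cap F(O)$ with $w\ne\beta$. Thus $w\notin\Gamma$. For $1\le j\le s_k$ we have $h^j(w_k)=F^{s_k-j}(z_k)\in O$. Hence $h^j(w)\in O$ for all $j\ge1$. By Lemma \ref{lem:local}(2), there is a disk $W$ centered at $w$ and disjoint from $\Gamma$ on which all the $h^j$ are univalent.

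For large $k$, the pullback of $W$ to $z_k$ by $F^{s_k}$ is $h^{s_k}(W)$, and has degree one. So the pullback $W_k$ of $W$ to $y_k$ by $f^{l+qs_k}$ has degree at most $d^l$. It avoids $\Gamma_{l+qs_k}$ and contains $y_k\in P$, so $W_k\subset P$ for large $k$. Therefore the pullback of $W$ to $x$ by $f^{n_k+l+qs_k}$ has degree at most $d^l\delta_0^2$. Since $w_k\to w\in W$, the elevator condition holds.
\end{proof}

\section{On minimal limit sets and persistent recurrence}\label{sec:minimal}

A \emph{box mapping} will mean a holomorphic map $g:\bU\to\bV$ of the following kind. Each of $\bU$ and $\bV$ is a finite union of Jordan domains with analytic boundaries and disjoint closures, $\bU\Subset\bV$, and $g$ maps each component of $\bU$ properly onto a component of $\bV$. The set $K_g$ of points that never leave $\bU$ is compact.

The components of $g^{-n}(\bV)$ are called \emph{$g$-pieces}. Their boundaries avoid $K_g$, and Lemma \ref{lem:entry} holds for them with the same proof. A $g$-piece, or a component of $K_g$, is \emph{critical} if it contains a critical point. A critical $g$-piece $Q'$ is a \emph{child} of a critical $g$-piece $Q$ if, for some $j\ge1$, the map $g^{j-1}$ sends $g(Q')$ conformally onto $Q$.

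We need the following theorem of Kozlovski--van Strien \cite{KS} and Qiu--Yin \cite{QY}; see \cite{PQRTY} for an account in the setting of maps $\bU\to\bV$. Part (1) is the Branner--Hubbard conjecture. Part (2) is the complex bound for the enhanced nest of \cite{KSS}, which relies on the covering lemma of Kahn and Lyubich \cite{KL}. Compare \cite[Lemma 3]{QY} and \cite[Corollary 6.3 and Theorem 6.8]{RYZ}.

\begin{thm}[Complex bounds]\label{th:bounds}
Let $g$ be a box mapping whose critical points all lie in $K_g$. Assume that no critical component of $K_g$ is eventually periodic, and that each component of $\bV$ contains at most one of them.
\begin{enumerate}
\item Every component of $K_g$ is a point.
\item Assume moreover that each critical orbit accumulates at every critical point, and that every critical $g$-piece has only finitely many children. Then for each critical point $c$ there are $\mu>0$ and $g$-pieces $c\in K_k\Subset K_k^+$, with depths tending to infinity, such that $\modu(K_k^+\sm\ol{K_k})\ge\mu$ and $K_k^+\sm K_k$ avoids the critical orbits.
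\end{enumerate}
\end{thm}

The next lemma isolates a minimal limit set from the rest of the dynamics.

\begin{lem}\label{lem:box}
Let $x\in X$ be wandering, and assume that $\omega_{f^m}(x)$ is minimal under $f^m$ for every $m\ge1$. Then some iterate $f^m$ restricts to a box mapping $g:\bU\to\bV$ which satisfies the hypotheses of Theorem \ref{th:bounds}(1), with $\bV\cap\Gamma=\emptyset$. The set $M=\omega_{f^m}(x)$ lies in $K_g$, consists of wandering points, and contains every critical point of $g$.
\end{lem}

\begin{proof}
By (P2) and Lemma \ref{lem:local}(1), the set $\omega_f(x)$ is not a cycle. Being minimal, it consists of wandering points, so it avoids $\Gamma_\infty$. By (P4) and compactness, there is $m$ such that $P_m(y)\Subset P_0(y)$ for all $y\in\omega_f(x)$. Replace $f$ by $f^m$ and put $M=\omega_f(x)$. Pulling back along orbits in $M$, we get
$$P_{n+1}(y)\Subset P_n(y)\qquad\text{for all }y\in M,\ n\ge0 .$$
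So $e(y)=\bigcap_nP_n(y)$ is compact and connected, and $f(e(y))\subset e(f(y))$. By (P3), the sets $e(y)$, $y\in M$, are pairwise disjoint. Hence none of them is eventually periodic.

Suppose that a critical point $c$ lies, at every depth, in a piece meeting $M$. The compact sets $\ol{P_n(c)}\cap M$ then have a common point $y$. As $y\notin\Gamma_\infty$, we get $c\in e(y)$. So we can choose $N$ such that, in each piece of depth $N$ meeting $M$, all the critical points lie in one set $e(y)$ with $y\in M$.

Let $\bV_0$ and $\bU_0$ be the unions of the pieces meeting $M$ of depth $N$ and $N+1$, respectively. Then $\bU_0\Subset\bV_0$, and the critical values of $f|_{\bU_0}$ lie in $\bU_0$. In each component $V$ of $\bV_0$, choose an analytic Jordan domain $V'$ with $\bU_0\cap V\Subset V'\Subset V$. Let $\bV$ be the union of the domains $V'$, and put $\bU=\bU_0\cap f^{-1}(\bV)$. The components of $\bU$ are analytic Jordan domains, and exactly one lies in each component of $\bU_0$, compactly. So $g=f|_\bU$ is a box mapping.

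For $y\in M$ we have $e(y)\subset\bU$, and so $e(y)\subset K_g$. The $g$-piece of depth $n$ containing $y$ lies in $P_{N+n}(y)$. Hence $e(y)$ is a component of $K_g$, and Theorem \ref{th:bounds}(1) applies. It gives $e(y)=\{y\}$, so the critical points of $g$ lie in $M$.
\end{proof}

\begin{prop}\label{prop:dichotomy}
Let $x\in X$ be a wandering point whose orbit contains no critical point. Then either $x$ satisfies the elevator condition, or the following holds. There are a wandering point $c\in X$ which is critical for an iterate of $f$, integers $n_k\to\infty$, and topological disks $c\in K_k\Subset K_k^+$ disjoint from $\Gamma$, such that
\begin{enumerate}
\item $\diam K_k^+\to0$ and $\inf_k\modu(K_k^+\sm\ol{K_k})>0$;
\item $f^{n_k}(x)\in K_k$, and the pullbacks of $K_k^+$ to $x$ by $f^{n_k}$ have bounded degree.
\end{enumerate}
\end{prop}

\begin{proof}
If some $\omega_{f^m}(x)$ is not minimal under $f^m$, apply Proposition \ref{prop:nonminimal} to $f^m$. Otherwise take $g$ and $M$ from Lemma \ref{lem:box}. Since $\bU$ is a neighborhood of $M$, the $f^m$-orbit of $x$ eventually lies in $K_g$. Replacing $x$ by a point of its orbit changes the degrees below by a bounded factor, so we assume $x\in K_g$. The orbit of $x$ enters every $g$-piece that meets $M$. Note also that $K_g\cap Q$ is compact for each $g$-piece $Q$.

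Suppose that $g$ has no critical point. Then $g^n$ maps the $g$-piece of depth $n$ containing $x$ conformally onto a component of $\bV$. One component occurs infinitely often, so the elevator condition holds.

Suppose that a critical $g$-piece $Q$ has infinitely many children $Q_k$. Their depths tend to infinity. Compose the first entry of $x$ into $Q_k$ with the iterate that maps $Q_k$ onto $Q$. This gives pullbacks of $Q$ to $x$ of bounded degree, so the elevator condition holds with $W=Q$.

In the remaining case Theorem \ref{th:bounds}(2) applies, because the critical points lie in the minimal set $M$. Take $c$, $K_k$ and $K_k^+$ from that theorem. By Theorem \ref{th:bounds}(1), the pieces $K_k^+$ shrink to $c$. Let $l_k$ be the first entry time of $x$ into $K_k$ under $g$. Since the orbit of $x$ avoids $c$, we have $l_k\to\infty$.

Let $V_k$ be the pullback of $K_k^+$ to $x$ by $g^{l_k}$, and let $\delta_k$ be its degree. The map $g^{l_k}:V_k\to K_k^+$ has $\delta_k-1$ critical points, counted with multiplicity. All of them are mapped into $K_k$, since $K_k^+\sm K_k$ avoids the critical orbits. If the preimage of $K_k$ in $V_k$ has $j$ components, these contain $\delta_k-j$ critical points in total. Hence $j=1$, and $\delta_k$ is the degree of $g^{l_k}:L_x(K_k)\to K_k$. This is bounded by Lemma \ref{lem:entry}. We take $n_k=ml_k$.
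\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:criterion}}
Only countably many points are preperiodic or have a critical point in their orbit. By the Lebesgue density theorem, it suffices to show that no other point $x\in X$ is a density point of $E$.

We claim that there are integers $n_k\to\infty$, topological disks $W_k$ disjoint from $\Gamma$, conformal maps $\psi_k:\D\to W_k$, and constants $\delta\ge1$, $\rho<1$ and $a>0$ such that
\begin{itemize}
\item[(a)] $f^{n_k}(x)\in\psi_k(D(0,\rho))$;
\item[(b)] the pullback $W_k'$ of $W_k$ to $x$ by $f^{n_k}$ has degree at most $\delta$;
\item[(c)] the set $H_k=D(0,\rho)\sm\psi_k^{-1}(E)$ has area at least $a$.
\end{itemize}

If $x$ satisfies the elevator condition, take $W_k=W$ and a fixed conformal map $\psi_k=\psi$. Then (b) holds, and (a) holds for $\rho$ close to $1$. Condition (c) holds because $E$ lies in the closed nowhere dense set $\J_f$.

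Otherwise use the second alternative of Proposition \ref{prop:dichotomy}. Take $W_k=K_k^+$ and $\psi_k(0)=c$. Again (b) holds. By the lower bound on the moduli and Gr\"otzsch's extremal theorem, $\psi_k^{-1}(K_k)\subset D(0,\rho)$ for some $\rho\in(1/2,1)$ independent of $k$. This gives (a). The orbit of $c$ consists of wandering points of $X$, and $f(E)\subset E$. So each iterate of $f$ is injective on the intersection of $E$ with some neighborhood of $c$. One of these iterates has a critical point at $c$, so Lemma \ref{lem:half} gives (c) for large $k$. The claim is proved.

Since $f(E)\subset E$, the set $f^{-n_k}(\psi_k(H_k))$ is disjoint from $E$. Lemma \ref{lem:pull} therefore gives radii $0<r_k\le C\dist(x,\partial W_k')$ with
$$\mes\big(D(x,r_k)\sm E\big)\ge r_k^2/C,$$
where $C$ does not depend on $k$. The disk $W_k'$ avoids $\Gamma_{n_k}$, and $\dist(x,\Gamma_n)\to0$ by Montel's theorem, because $x\in\J_f$. So $r_k\to0$, and $x$ is not a density point of $E$. \qed

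\subsection{Proof of Theorem \ref{th:poly}}
By Sullivan's theorem, some iterate $f^n(U)$ is a periodic attracting or parabolic component. We have $\partial U\subset f^{-n}(\partial f^n(U))$, and preimages of null sets are null. After passing to an iterate, we may therefore assume $f(U)=U$.

Suppose that $\J_f$ is disconnected. The component $K$ of the filled Julia set containing $U$ is fixed and contains a critical point. So it is the filled Julia set of a polynomial-like restriction of $f$; see \cite[Section 2]{QY}. The straightening map \cite{DH} is quasiconformal, and hence preserves null sets. It sends $U$ to a fixed attracting or parabolic component of a polynomial with connected Julia set. So we may assume that $\J_f$ is connected.

By Proposition \ref{prop:polypuzzle}, an iterate of $f$ has a puzzle adapted to $\partial U$. By Lemma \ref{lem:circle}, this iterate is locally injective on $\partial U$. Theorem \ref{th:criterion}, with $E=X=\partial U$, gives $\mes(\partial U)=0$. \qed

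\subsection{Proof of Theorem \ref{th:newton}}
If $d=2$, the Julia set is a quasicircle and has zero area. Let $d\ge3$. Since $\J_f$ is connected, there are no Herman rings. As above, we may assume that $U$ is a periodic attracting or parabolic component.

If $U$ is an immediate root basin, apply Proposition \ref{prop:newtonpuzzle} and Theorem \ref{th:criterion} with $X=\partial U$ and $E=\partial U\sm\Omega$. As $\Omega$ is countable, $\partial U$ has zero area.

Otherwise $U$ avoids $\Gamma_\infty=B_f\cup\Omega$, so it lies in one piece $P_n$ of each depth $n$. By \eqref{eq:nested}, we have $P_n\Subset P_0$ for some multiple $n$ of the period of $U$. Then $f^n:P_n\to P_0$ is polynomial-like. Its degree is at least two, because $U$ contains a critical point of $f^n$. The domain $U$ is a component of the interior of its filled Julia set. Straightening and Theorem \ref{th:poly} give $\mes(\partial U)=0$. \qed

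\subsection{Proof of Corollary \ref{cor:lim}}
We may assume $d\ge3$. We check that the puzzle of Theorem \ref{th:WYZ} is adapted to $X=\J_f$. Conditions (P1) and (P4) hold as before. By \cite[Proposition 4.6 and Lemmas 7.3, 7.4]{RYZ}, we have $\bigcap_nP_n(z)=\{z\}$ for every $z\in\J_f\sm\Omega$. Together with Theorem \ref{th:WYZ}(3), this gives (P3) as in Proposition \ref{prop:newtonpuzzle}.

Let $z\in\J_f\sm\Omega$ be periodic. By \eqref{eq:nested} and the shrinking of its pieces, a deep piece around $z$ has a univalent pullback to $z$ which is compactly contained in it. So $z$ is repelling by the Schwarz lemma. This gives (P2), and Theorem \ref{th:criterion} applies. \qed

\end{document}
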